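\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\intr}{int}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\lm}{lm}
\DeclareMathOperator{\ini}{in}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Minkowski's second theorem for centered bodies]{Minkowski's second theorem for centered convex bodies: sharp constant, equality and stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K\subset\R^n$ be a convex body with barycenter $0$ and successive minima $\lambda_1,\dots,\lambda_n$ with respect to $\Z^n$. We prove that $\lambda_1\cdots\lambda_n\vol(K)\le (n+1)^n/n!$, as conjectured by Henk, Henze and Hern\'andez Cifre. Equality holds only for dilates of unimodular images of Ehrhart's simplex, and this classification is stable with the optimal linear rate. The results contain Ehrhart's volume inequality, proved by OpenAI, and its equality case, proved by Liu. The main tool is a sharp bound for weighted multiplicities of Laurent polynomials.
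\end{abstract}

\maketitle

\section{Introduction}

A \emph{convex body} is a compact convex set with nonempty interior. It is \emph{centered} if its barycenter is $0$. For a convex body $K\subset\R^n$ with $0\in\intr K$, put $\|x\|_K=\min\{t\ge0:x\in tK\}$. The \emph{successive minimum} $\lambda_i=\lambda_i(K)$ is the least $t$ such that $tK$ contains $i$ linearly independent points of $\Z^n$. Other lattices reduce to $\Z^n$ by a linear map. We write
\[
\Pi=\lambda_1\cdots\lambda_n,\qquad
S_n=(n+1)\conv\{0,e_1,\dots,e_n\}-(1,\dots,1),\qquad V_n=\frac{(n+1)^n}{n!}.
\]
The simplex $S_n$ is centered, has volume $V_n$, and all its successive minima equal $1$.

\subsection*{Previous results}
Ehrhart \cite{Ehr} conjectured that a centered body with no nonzero interior lattice point has volume at most $V_n$. Equivalently, every centered body satisfies
\begin{equation}\label{eq:ehrhart}
\lambda_1^n\vol(K)\le V_n .
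\end{equation}
After partial results, notably \cite{BB,NP}, this was proved by OpenAI \cite[Chapter 8]{OAI}; see also \cite{Ms}. Liu \cite[Theorem 1.3]{Liu} then proved that equality holds in \eqref{eq:ehrhart} only if $\lambda_1K=US_n$ with $U\in\GL_n(\Z)$.

Inequality \eqref{eq:ehrhart} is the analogue of Minkowski's first theorem. Henk, Henze and Hern\'andez Cifre \cite[Section 1]{HHH} conjectured the analogue of Minkowski's second theorem, in which $\lambda_1^n$ is replaced by the larger quantity $\lambda_1\cdots\lambda_n$. They proved it for $n=2$ and for simplices, and in general with $4^n$ in place of $V_n$. Combining \eqref{eq:ehrhart} with the Rogers--Chabauty bound \cite[\S18]{GL} gives the constant $2^{(n-1)/2}V_n$, which is still too large by an exponential factor. To our knowledge the conjecture was open for every $n\ge3$, and no quantitative stability theorem was known even for \eqref{eq:ehrhart}.

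\subsection*{New results}

\begin{thm}\label{thm:main}
Every centered convex body $K\subset\R^n$ satisfies
\begin{equation}\label{eq:main}
\lambda_1\cdots\lambda_n\vol(K)\le\frac{(n+1)^n}{n!}.
\end{equation}
Equality holds if and only if $K=cUS_n$ for some $c>0$ and $U\in\GL_n(\Z)$.
\end{thm}

In particular, equality forces $\lambda_1=\dots=\lambda_n$. This differs from Minkowski's theorem for symmetric bodies, where every coordinate box is extremal.

\begin{thm}\label{thm:stab}
For every $n$ there are $\eps_n,C_n>0$ with the following property. If $K\subset\R^n$ is a centered convex body and $\lambda_1\cdots\lambda_n\vol(K)\ge(1-\eps)V_n$ with $0\le\eps\le\eps_n$, then for some $U\in\GL_n(\Z)$,
\[
\lambda_nK\subset(1+C_n\eps)\,US_n\qquad\text{and}\qquad\lambda_n\le(1+C_n\eps)\lambda_1 .
\]
\end{thm}

In Ehrhart's setting this gives the following statement, whose case $\eps=0$ is Liu's theorem.

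\begin{cor}\label{cor:stab}
For suitable $\eps_n,C_n>0$, let $K\subset\R^n$ be a centered convex body with $\intr K\cap\Z^n=\{0\}$ and $\vol(K)\ge(1-\eps)V_n$, where $0\le\eps\le\eps_n$. Then for some $U\in\GL_n(\Z)$,
\[
(1-C_n\eps^{1/n})\,US_n\subset K\subset(1+C_n\eps)\,US_n,\qquad \vol(K\,\triangle\,US_n)\le C_n\eps .
\]
For $n\ge2$, none of the three exponents of $\eps$ can be improved.
\end{cor}

The threshold $\eps_n$ comes from a compactness argument and is not explicit. We also prove a version of \eqref{eq:main} with no assumption on the barycenter.

\begin{thm}\label{thm:cap}
For every convex body $K\subset\R^n$ with $0\in\intr K$ there is a closed half-space $H$ with $0\in\partial H$ and
$\lambda_1\cdots\lambda_n\vol(K\cap H)\le n^n/n!$.
\end{thm}

Gr\"unbaum's inequality \cite{Gru} says that $\vol(K\cap H)\ge(\frac n{n+1})^n\vol(K)$ when $K$ is centered. So Theorem \ref{thm:cap} implies \eqref{eq:main}, and it is sharp for $S_n$.

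\subsection*{Method and credit}
Counting Laurent polynomials by their order of vanishing at a point is taken from \cite{OAI}, which follows Fujita \cite{Fuj}. We do not use the Monge--Amp\`ere potential or the Bergman kernel rays of \cite{OAI,Liu}. They are replaced by a multiplicity estimate for a single polynomial (Section \ref{sec:mult}). Its proof adds one variable at a time and changes the integrability exponent between the steps, and this is how the different minima enter.

Section \ref{sec:roof} turns the estimate into an affine function on $K$, in the spirit of the concave transform of Boucksom and Chen \cite{BC}. Section \ref{sec:eq} treats equality. The idea of finding pyramid apices in a dense set of directions is Liu's \cite[Sections 5--6]{Liu}; the exclusion of unequal minima is new. Section \ref{sec:stab} proves stability. It uses a quantitative form of the bound for bodies in an orthant from \cite[Theorem 1.5 and Remark 3.2]{BB}.

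Besides standard facts from convexity and the geometry of numbers, we use two results. Here $dA$ is Lebesgue measure and $\mathbb D$ is the unit disc.

\smallskip\noindent
\textbf{(OT)} (Ohsawa--Takegoshi \cite{OT}; in this form, B\l ocki \cite[Theorem 1]{Blo}.) \emph{Let $\Omega\subset\C^{d-1}\times\mathbb D$ be a pseudoconvex domain, let $\phi$ be plurisubharmonic on $\Omega$, and let $\Omega'=\Omega\cap\{z_d=0\}$. Every holomorphic $g$ on $\Omega'$ has a holomorphic extension $G$ to $\Omega$ with $\int_\Omega|G|^2e^{-\phi}dA\le\pi\int_{\Omega'}|g|^2e^{-\phi}dA$.}

\smallskip\noindent
\textbf{(CL)} (Liu \cite[Theorem 7.2]{Liu}, a short consequence of Haj\'os's theorem.) \emph{The only lattice $\Lambda\subset\R^n$ of determinant $1$ with $\Lambda\cap\intr S_n=\{0\}$ is $\Z^n$.}

\section{A multiplicity estimate}\label{sec:mult}

We identify $\Z^i$ and $\R^i$ with the sets of vectors whose last $n-i$ coordinates vanish. We order $\R^n$ lexicographically: $x\prec y$ if the \emph{last} nonzero coordinate of $y-x$ is positive.

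Let $f=\sum c_mz^m$ be a nonzero Laurent polynomial over $\C$. Its \emph{exponents} are the $m\in\Z^n$ with $c_m\ne0$, and $\lm(f)$ is its $\prec$-least exponent. For $w\in\R^n_{>0}$ put
\begin{equation}\label{eq:v}
v_w(f)=\min\Bigl\{\langle w,\alpha\rangle:\alpha\in\Z^n_{\ge0},\ \sum_mc_mm^\alpha\ne0\Bigr\},\qquad v_w(0)=\infty .
\end{equation}
This is the weighted order at $\zeta=0$ of the power series $f(e^{\zeta_1},\dots,e^{\zeta_n})$, where $\zeta_i$ has weight $w_i$. Both $\lm$ and $v_w$ turn products into sums.

\begin{thm}\label{thm:mult}
Let $f$ be a Laurent polynomial with $\lm(f)=0$. Let $f_i$ be the sum of its terms with exponents in $\Z^i$, and let $P_i\subset\R^i$ be the convex hull of the exponents of $f_i$. Suppose that $0<\mu_1\le\dots\le\mu_n$ and
\[
\mu_iP_i\cap\Z^i\subset\Z^{i-1}\qquad(1\le i\le n).
\]
Then $v_w(f)\le\sum_iw_i/\mu_i$ for every $w\in\R_{>0}^n$.
\end{thm}

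The polynomials $\prod_i(1-z_i)^{d_i}$ with $d_1\ge\dots\ge d_n\ge1$ show that the bound is sharp. For the proof we need a variant of (OT). If $i=1$ below, then $D$ is a point of mass $1$.

\begin{lem}\label{lem:OT}
Let $\tau>0$ and $D=(\C^*)^{i-1}$. Let $\phi$ be plurisubharmonic on $D\times\C$, with $I=\int_De^{-\phi(z',0)}dA<\infty$. There is a holomorphic function $G$ on $D\times\C$ with $G(z',0)=1$ and
\[
\int_{D\times\C}|G|^2e^{-\phi}\,e^{-\tau|\log|z_i||}\,\frac{dA}{|z_i|^2}\le C_\tau I,
\]
where $C_\tau$ depends only on $\tau$.
\end{lem}

\begin{proof}
Fix an integer $N\ge2/\tau$. Apply (OT) on $\{(z',b,a):z'\in D,\ 0<|b|<1,\ |a|<1\}$, with the weight $\phi(z',(a/b)^N)$, to the function $1$ on $\{a=0\}$. We get an extension of squared norm at most $\pi^2I$.

Average it over the compact group of maps $(a,b)\mapsto(\alpha a,\beta b)$ with $|\alpha|=|\beta|=1$ and $\alpha^N=\beta^N$. This keeps the value $1$ on $\{a=0\}$ and does not increase the norm. The Laurent expansion of the average in $(a,b)$ contains only the monomials $(a/b)^{Nj}$ with $j\ge0$. So the average equals $G(z',(a/b)^N)$, with $G$ holomorphic on $D\times\C$.

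Substitute $a=ub$ and integrate over $|b|<\min(1,|u|^{-1})$. This gives
\[
\frac\pi2\int_{D\times\C}|G(z',u^N)|^2e^{-\phi(z',u^N)}e^{-2|\log|u||}\,\frac{dA}{|u|^2}\le\pi^2I .
\]
The substitution $z_i=u^N$ now proves the lemma with $C_\tau=2\pi N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mult}]
Normalize $f$ so that its constant term is $f_0=1$. Since $\lm(f)=0$, the function $f_i$ is holomorphic on $(\C^*)^{i-1}\times\C$ and $f_i(z',0)=f_{i-1}(z')$. By compactness of $P_i$ we can fix $\eta>0$ such that
\begin{equation}\label{eq:Q}
Q_i:=\mu_i\bigl(P_i+[-\eta,\eta]^i\bigr)\quad\text{satisfies}\quad Q_i\cap\Z^i\subset\Z^{i-1}\qquad(1\le i\le n).
\end{equation}
Let $\rho_1,\dots,\rho_n\in(0,1]$. Constants denoted by $C$ do not depend on the $\rho_j$. Write $x_j=\log|z_j|$. For $0\le i\le n$ and $c\in\{1,\dots,n+1\}$ define
\[
M_{i,c}(z)=\max_{|\zeta_j|\le c\rho_j}\bigl|f_i(z_1e^{\zeta_1},\dots,z_ie^{\zeta_i})\bigr|,\qquad
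h_{i,c}(z)=\frac{e^{-\eta(|x_1|+\dots+|x_i|)}}{M_{i,c}(z)}.
\]
Thus $h_{0,c}=1$. For $i\ge1$, the function $M_{i,c}$ is continuous on $(\C^*)^{i-1}\times\C$ and satisfies $M_{i,c}(z',0)=M_{i-1,c}(z')$. It is positive, because $f_i$ and $f_{i-1}$ are nonzero. Its logarithm is a continuous supremum of plurisubharmonic functions, so it is plurisubharmonic.

All $L^p$ norms on $(\C^*)^i$ are taken for the Haar measure $d\nu=dA/|z_1\cdots z_i|^2$. Put $p_i=2\mu_i$ and $p_{n+1}=\mu_{n+1}=\infty$.

\smallskip\noindent\emph{Step 1: adding a variable.} We claim that
\begin{equation}\label{eq:step1}
\|h_{i,c}\|_{p_i}\le C\,\|h_{i-1,c}\|_{p_i}.
\end{equation}
We may assume that the right side is finite. Apply Lemma \ref{lem:OT} with $\tau=p_i\eta$ and the plurisubharmonic weight
\[
\phi=p_i\log M_{i,c}+\sum_{j<i}(p_i\eta|x_j|+2x_j).
\]
We obtain a holomorphic $G$ with $G(z',0)=1$ and
\begin{equation}\label{eq:G}
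\int|G|^2h_{i,c}^{p_i}\,d\nu\le C\int h_{i-1,c}^{p_i}\,d\nu<\infty .
\end{equation}
Let $\sigma$ be the support function of $Q_i$. Since $M_{i,c}(z)\le C\max_{m\in P_i}e^{\langle m,x\rangle}$, we have $h_{i,c}^{p_i}\ge C^{-1}e^{-2\sigma(x)}$. By Parseval's identity in the angular variables, every exponent $m$ in the Laurent series of $G$ satisfies
\[
\int_{\R^i}e^{2\langle m,x\rangle-2\sigma(x)}dx<\infty .
\]
If $m\notin Q_i$, the integrand exceeds $1$ on an open cone. Hence $m\in Q_i$, and so $m\in\Z^{i-1}$ by \eqref{eq:Q}. Thus $G$ does not depend on $z_i$. It follows that $G\equiv1$, and \eqref{eq:G} becomes \eqref{eq:step1}.

\smallskip\noindent\emph{Step 2: raising the exponent.} We claim the Nikol'skii-type inequality
\begin{equation}\label{eq:step2}
\|h_{i,c+1}\|_{p_{i+1}}\le C\,(\rho_1\cdots\rho_i)^{-(1/\mu_i-1/\mu_{i+1})}\,\|h_{i,c}\|_{p_i}\qquad(c\le n).
\end{equation}
If $|\zeta_j|\le\rho_j$ for all $j$, then $M_{i,c}(ze^\zeta)\le M_{i,c+1}(z)$, and hence $h_{i,c+1}(z)\le e^{n\eta}h_{i,c}(ze^\zeta)$. The map $\zeta\mapsto ze^\zeta$ is injective on this polydisc and carries $dA$ to $d\nu$. Averaging the $p_i$-th power over the polydisc gives
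\[
\|h_{i,c+1}\|_\infty\le C(\rho_1\cdots\rho_i)^{-1/\mu_i}\|h_{i,c}\|_{p_i}.
\]
Also $h_{i,c+1}\le h_{i,c}$. Now \eqref{eq:step2} follows from $\|h\|_q\le\|h\|_p^{p/q}\|h\|_\infty^{1-p/q}$ with $p=p_i\le q=p_{i+1}$.

\smallskip\noindent\emph{Step 3: iteration.} Start from $h_{0,1}=1$. For $i=1,\dots,n$ in turn, apply \eqref{eq:step1} and then \eqref{eq:step2}, both with $c=i$. The exponents telescope, and we get
$\|h_{n,n+1}\|_\infty\le C\prod_j\rho_j^{-1/\mu_j}$.
As $h_{n,n+1}$ is continuous, we may evaluate it at $z=(1,\dots,1)$:
\[
\max_{|\zeta_j|\le(n+1)\rho_j}|f(e^{\zeta})|\ge C^{-1}\prod_j\rho_j^{1/\mu_j}.
\]
Take $\rho_j=t^{w_j}$ and let $t\downarrow0$. The left side is $O(t^{v_w(f)})$, so $v_w(f)\le\sum_jw_j/\mu_j$.
\end{proof}

\section{The inequalities}\label{sec:roof}

Let $K$ be a convex body with $0\in\intr K$. We call the coordinates with respect to a basis of the lattice \emph{adapted} if
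\begin{equation}\label{eq:adapted}
\|m\|_K\ge\lambda_i\qquad\text{for all }m\in\Z^i\setminus\Z^{i-1}\text{ and }1\le i\le n.
\end{equation}
Such coordinates exist. Choose successively a lattice vector $a_i$ outside the span of $a_1,\dots,a_{i-1}$ with $\|a_i\|_K$ minimal. These norms are nondecreasing, so $\|a_i\|_K\ge\lambda_i$. Then take a lattice basis that defines the same flag of subspaces as $a_1,\dots,a_n$.

Fix adapted coordinates and put $v=v_{(\lambda_1,\dots,\lambda_n)}$. For an integer $k\ge1$ and $s>0$ let
\[
R_k=\operatorname{span}_\C\{z^m:m\in kK\cap\Z^n\},\qquad F_{k,s}=\{f\in R_k:v(f)\ge ks\}.
\]
Then $R_kR_l\subset R_{k+l}$. By \eqref{eq:v}, the subspace $F_{k,s}$ is cut out by one linear condition for each $\alpha\in\Z^n_{\ge0}$ with $\sum\lambda_i\alpha_i<ks$. Hence, for fixed $s$ and $k\to\infty$,
\begin{equation}\label{eq:dim}
\dim F_{k,s}\ge k^n\Bigl(\vol(K)-\frac{s^n}{n!\,\Pi}\Bigr)-o(k^n).
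\end{equation}
For a finite-dimensional space $W$ of Laurent polynomials, write $\lm(W)=\{\lm(f):0\ne f\in W\}$. Gaussian elimination gives $\#\lm(W)=\dim W$.

\begin{prop}\label{prop:roof}
There is an affine function $\ell$ with $\ell(0)=n$ and $\ell\ge0$ on $K$ such that, for all $k\ge1$ and $s>0$,
\begin{equation}\label{eq:roof}
\lm(F_{k,s})\subset kK_s,\qquad\text{where }K_s=\{x\in K:\ell(x)\ge s\}.
\end{equation}
Consequently,
\begin{equation}\label{eq:caps}
\vol\{x\in K:\ell(x)<s\}\le\frac{s^n}{n!\,\Pi}\qquad(s>0).
\end{equation}
\end{prop}

\begin{proof}
Suppose that $f\in R_k$ and $\lm(f)=0$. By \eqref{eq:adapted}, Theorem \ref{thm:mult} applies with $\mu_i=\theta\lambda_i/k$ for any $\theta\in(0,1)$. Letting $\theta\uparrow1$ gives
\begin{equation}\label{eq:atzero}
v(f)\le nk .
\end{equation}

Let $\Gamma\subset\R^n\times\R$ be the convex hull of all points $(\lm(g)/k,\,v(g)/k)$ with $k\ge1$ and $0\ne g\in R_k$. We claim that $\Gamma$ misses the ray $\{0\}\times(n,\infty)$. Otherwise there are finitely many nonzero $g_j\in R_{k_j}$ and numbers $c_j\ge0$ with
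\[
\sum c_j=1,\qquad\sum c_j\lm(g_j)/k_j=0,\qquad\sum c_jv(g_j)/k_j>n .
\]
The two equations and the conditions $c_j\ge0$ define a rational polytope, so we may take the $c_j$ rational. Choose $k$ such that all $kc_j/k_j$ are integers. Then $\prod_jg_j^{kc_j/k_j}\in R_k$ contradicts \eqref{eq:atzero}.

Separate $\Gamma$ from the ray by a hyperplane. This gives $(\alpha,\beta)\ne0$ with $\beta\ge0$ and $\langle\alpha,x\rangle+\beta y\le\beta n$ on $\Gamma$. Monomials show that $(x,0)\in\Gamma$ for every rational $x\in K$. Since $0\in\intr K$, it follows that $\beta>0$. The function $\ell(x)=n-\langle\alpha,x\rangle/\beta$ satisfies $y\le\ell(x)$ on $\Gamma$. Hence $\ell\ge0$ on $K$ and \eqref{eq:roof} holds.

Finally, \eqref{eq:roof} gives $\dim F_{k,s}\le k^n\vol(K_s)+o(k^n)$. Comparing with \eqref{eq:dim} proves \eqref{eq:caps}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cap}]
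The set $\{\ell\le n\}$ contains a closed half-space with $0$ on its boundary. Let $s\downarrow n$ in \eqref{eq:caps}.
\end{proof}

\begin{lem}\label{lem:slack}
Let $K$ be centered, let $\ell$ be affine with $\ell\ge0$ on $K$ and $\ell(0)=n$, and let $D>0$. Put
\[
\Delta(s)=\frac{s^n}{n!\,D}-\vol\{x\in K:\ell(x)<s\},\qquad T=\bigl(n!\,D\vol(K)\bigr)^{1/n}.
\]
Then
\[
\frac{n}{n+1}\,T+\frac1{\vol(K)}\int_0^T\Delta(s)\,ds\le n .
\]
\end{lem}

\begin{proof}
The mean of $\ell$ over $K$ is $\ell(0)=n$. Therefore
\[
n=\int_0^\infty\frac{\vol\{x\in K:\ell(x)\ge s\}}{\vol(K)}\,ds\ge\int_0^T\Bigl(1-\frac{s^n}{T^n}+\frac{\Delta(s)}{\vol(K)}\Bigr)ds.\qedhere
\]
\end{proof}

\begin{proof}[Proof of \eqref{eq:main}]
Apply Lemma \ref{lem:slack} to the function $\ell$ of Proposition \ref{prop:roof}, with $D=\Pi$. By \eqref{eq:caps} we have $\Delta\ge0$. Hence $T\le n+1$, which is \eqref{eq:main}.
\end{proof}

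\begin{rem}
For the weaker inequality \eqref{eq:ehrhart}, complex analysis can be avoided by a group-ring argument in the manner of Olson \cite{Ols}. Work over $\mathbb F_p$, assume $\lambda_1=1$, and let $v$ be the order of vanishing at $(1,\dots,1)$. Let $f\in R_k$ with $\lm(f)=0$, and let $q$ be a power of $p$. Then $f^{\lfloor(q-1)/k\rfloor}$ has a nonzero constant term and no other exponent in $q\Z^n$. So it is nonzero modulo the elements $z_i^q-1=(z_i-1)^q$, and its order is at most $n(q-1)$. Letting $q\to\infty$ gives \eqref{eq:atzero}. The rest of this section then applies with $\Pi$ replaced by $1$.
\end{rem}

\section{The equality case}\label{sec:eq}

The bodies $cUS_n$ attain equality in \eqref{eq:main}. Throughout this section, $K$ is centered and $\Pi\vol(K)=V_n$.

Call $a\in K$ an \emph{apex} if there is an affine function $\beta_a$ with $\beta_a(a)=1$ and
\[
K=\conv\bigl(\{a\}\cup(K\cap\{\beta_a=0\})\bigr).
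\]
Then $a$ is an extreme point of $K$, and $\beta_a$ vanishes at every other extreme point. So $\beta_a$ is determined by $a$, and the apices of $K$ are affinely independent. In particular there are at most $n+1$ of them.

\begin{lem}\label{lem:apex}
Fix adapted coordinates, and let $\ell$ be as in Proposition \ref{prop:roof}. The $\prec$-largest point $a$ of $K$ is an apex, and $\ell=(n+1)(1-\beta_a)$. Moreover,
\begin{equation}\label{eq:full}
\dim F_{k,s}=\#(kK_s\cap\Z^n)-o(k^n)\qquad(0<s<n+1).
\end{equation}
\end{lem}

\begin{proof}
In Lemma \ref{lem:slack} with $D=\Pi$ we have $T=n+1$. So $\Delta=0$ almost everywhere on $[0,n+1]$. Thus $\ell$ is not constant, and by continuity
\[
\vol\{x\in K:\ell(x)\le s\}=\frac{s^n}{n!\,\Pi}=\Bigl(\frac s{n+1}\Bigr)^n\vol(K)\qquad(0\le s\le n+1).
\]
Together with \eqref{eq:dim} and \eqref{eq:roof}, this gives \eqref{eq:full}. It also shows that $\min_K\ell=0$ and $\max_K\ell=n+1$.

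Choose $b\in K$ with $\ell(b)=0$. For $0<s\le n+1$, the convex body $b+\frac s{n+1}(K-b)$ is contained in $K\cap\{\ell\le s\}$ and has the same volume. So the two are equal. It follows that $b$ is the only zero of $\ell$ on $K$, and that every point of $K$ lies on a segment from $b$ to $K\cap\{\ell=n+1\}$. Hence $b$ is an apex and $\ell=(n+1)(1-\beta_b)$. It remains to prove that $\ell(a)=0$.

For $x\in K$ put
\[
d_i(x)=\max\{y_i-x_i:\ y\in K,\ y_j=x_j\text{ for all }j>i\}.
\]
These functions are nonnegative and vanish at $a$. They are upper semicontinuous because $K$ is compact. Let $f=\sum c_uz^u\in R_k$ have $\lm(f)=m$. The polynomial
\[
Q(x)=\prod_{i=1}^n\ \prod_{1\le j\le kd_i(m/k)}(x_i-m_i-j)
\]
vanishes at every lattice point $u\succ m$ of $kK$, but not at $m$. So $\sum_uc_uQ(u)\ne0$, and \eqref{eq:v} gives
\begin{equation}\label{eq:top}
v(f)\le k\sum_i\lambda_id_i(m/k).
\end{equation}
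Suppose that $\ell(a)>0$, and fix $s$ with $0<s<\ell(a)$. There is a ball $B$ about $a$ such that $\sum_i\lambda_id_i<s<\ell$ on $B\cap K$. The lattice points of $k(B\cap K)$ lie in $kK_s$. By \eqref{eq:top}, none of them lies in $\lm(F_{k,s})$. Since $\vol(B\cap K)>0$, this contradicts \eqref{eq:roof} and \eqref{eq:full}.
\end{proof}

Let $r$ be the largest index with $\lambda_r=\lambda_1$, and write $x=(x',x'')\in\R^r\times\R^{n-r}$. We regard linear forms on $\R^r$ as functions of $x$ through $x'$. Consider the coordinate changes
\begin{equation}\label{eq:change}
(x',x'')\longmapsto(Ax',\pm x''),\qquad A\in\GL_r(\Z).
\end{equation}
They preserve \eqref{eq:adapted}. They also preserve $v$, because they mix only the variables $\zeta_1,\dots,\zeta_r$, which have equal weights. So they change the order $\prec$ but leave the spaces $F_{k,s}$ unchanged.

Let $Y^+$ and $Y^-$ be the sets of points of $K$ at which $x''$ is lexicographically largest and smallest, respectively. Each is a compact convex subset of a translate of $\R^r$. If $r=n$, both equal $K$.

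\begin{lem}\label{lem:faces}
Each of $Y^+$ and $Y^-$ is the convex hull of a set of apices of $K$.
\end{lem}

\begin{proof}
Every primitive integer form $\psi$ on $\R^r$ is the $r$-th coordinate after a change \eqref{eq:change} that fixes $x''$. The largest point of $K$ in the new order lies in $Y^+$ and maximizes $\psi$ on $Y^+$. By Lemma \ref{lem:apex} it is an apex. The directions of such forms are dense, and there are only finitely many apices. So $Y^+$ has the same support function as the convex hull of the apices it contains. For $Y^-$, replace $x''$ by $-x''$.
\end{proof}

\begin{prop}\label{prop:equal}
We have $r=n$.
\end{prop}

\begin{proof}
Suppose that $r<n$, so that $\lambda_r<\lambda_{r+1}$.

\smallskip\noindent\emph{Step 1: a form that is constant on $Y^+$.}
Since $K$ has interior points, $Y^+$ and $Y^-$ are disjoint. By Lemma \ref{lem:faces} they are spanned by disjoint subsets of an affinely independent set. Their direction spaces therefore meet only in $0$, and they cannot both equal $\R^r$. After replacing $x''$ by $-x''$ if necessary, there is a nonzero real linear form $\xi$ on $\R^r$ that is constant on $Y^+$.

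The group $\ker\xi\cap\Z^r$ has rank less than $r$. After a change of $x'$ we may assume that
\begin{equation}\label{eq:ker}
\ker\xi\cap\Z^r\subset\Z^{r-1}.
\end{equation}
From now on $\prec$, $\lm$, $a$, $\ell$ and $K_s$ refer to these coordinates. Fix $\eta>0$ so small that every $m\in\lambda_{r+1}K\cap\Z^r$ with $|\xi(m)|\le\eta\lambda_{r+1}$ has $\xi(m)=0$.

\smallskip\noindent\emph{Step 2: a better bound for thin polynomials.}
Let $\ini(f)$ be the sum of the terms $c_mz^m$ of $f$ for which $m''$ is lexicographically least. Call a nonzero $f\in R_k$ \emph{thin} if $|\xi(m)|\le\eta k$ for all exponents $m$ of $\ini(f)$. Since $\ini(fg)=\ini(f)\ini(g)$, a product of two thin elements of $R_k$ is thin in $R_{2k}$.

Let $f\in R_k$ be thin with $\lm(f)=0$. Then $\ini(f)=f_r$ in the notation of Theorem \ref{thm:mult}. By \eqref{eq:ker} and the choice of $\eta$, that theorem applies for every $\theta\in(0,1)$ with
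\[
\mu_r=\theta\lambda_{r+1}/k,\qquad\mu_i=\theta\lambda_i/k\quad(i\ne r).
\]
Hence
\begin{equation}\label{eq:thin}
v(f)\le ks_0,\qquad\text{where }s_0=n-1+\lambda_r/\lambda_{r+1}<n .
\end{equation}
Fix $s\in(s_0,n)$. We will construct a thin polynomial that violates \eqref{eq:thin}.

\smallskip\noindent\emph{Step 3: two more orders.}
Fix $k$. For each sign there is a primitive integer form $\psi^\pm$ on $\R^r$ such that:
\begin{enumerate}
\item[(i)] $\psi^\pm(a)>\psi^\pm(b)$ for every vertex $b\ne a$ of the polytope $Y^+$;
\item[(ii)] if $m,u\in kK\cap\Z^n$ and $\pm\xi(m)<\pm\xi(u)$, then $\psi^\pm(m)<\psi^\pm(u)$.
\end{enumerate}
Indeed, these are finitely many strict homogeneous inequalities. Let $\psi_0$ be a form exposing the vertex $a$ of $Y^+$. Since $\xi$ is constant on $Y^+$, the form $\pm\xi+t\psi_0$ satisfies the inequalities for small $t>0$. So they define a nonempty open cone, which contains a primitive integer form.

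Make $\psi^\pm$ the $r$-th coordinate by a change \eqref{eq:change} that fixes $x''$. Let $\lm^\pm$ denote the least exponent in the resulting order. By (i), the largest point of $K$ in this order is still $a$. By Lemma \ref{lem:apex}, the associated affine function is still $\ell$. Therefore \eqref{eq:roof} gives
\begin{equation}\label{eq:pm}
\lm^\pm(F_{k,s})\subset kK_s .
\end{equation}
This inclusion has no error term, so it does not matter that the orders depend on $k$.

\smallskip\noindent\emph{Step 4: there are many thin polynomials.}
For $y\in\Z^{n-r}$, consider the $f\in F_{k,s}$ all of whose exponents satisfy $m''\succeq y$. Let $W_y$ be the vector space formed by their parts with $m''=y$. Every nonzero element of $W_y$ is $\ini(f)$ for some $f\in F_{k,s}$. All three orders compare $m''$ first, and in the same way. Hence $\lm(F_{k,s})$ is the disjoint union of the sets $\lm(W_y)$, and the same holds for $\lm^\pm$. In particular $\sum_y\dim W_y=\dim F_{k,s}$.

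Let $W_y^\pm\subset W_y$ be the subspace of elements all of whose exponents satisfy $\pm\xi\ge-\eta k$. By (ii), a nonzero $g\in W_y$ lies in $W^\pm_y$ if and only if $\pm\xi(\lm^\pm g)\ge-\eta k$. So the codimension of $W_y^\pm$ in $W_y$ is the number of $m\in\lm^\pm(W_y)$ with $\pm\xi(m)<-\eta k$.

Put $Z=K_s\cap\{|\xi|\le\eta\}$. Summing over $y$ and using \eqref{eq:pm} and \eqref{eq:full}, we get
\begin{align*}
\sum_y\dim(W_y^+\cap W_y^-)&\ge\dim F_{k,s}-\#\{m\in kK_s\cap\Z^n:|\xi(m)|>\eta k\}\\
&=\#(kZ\cap\Z^n)-o(k^n).
\end{align*}
The sets $\lm(W_y^+\cap W_y^-)$ are disjoint subsets of $kZ$. So all but $o(k^n)$ lattice points of $kZ$ have the form $\lm(f)$ with $f\in F_{k,s}$ thin.

Since $\ell(0)=n>s$, the set $Z$ contains a ball about $0$. For large $k$ there are therefore thin $f,g\in F_{k,s}$ with $\lm(g)=-\lm(f)$. Then $fg\in R_{2k}$ is thin, $\lm(fg)=0$, and $v(fg)\ge2ks>2ks_0$. This contradicts \eqref{eq:thin}.
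\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:equal} and Lemma \ref{lem:faces}, all the minima are equal and $K$ is a simplex. So $\lambda_1K$ is a centered simplex of volume $V_n$. Hence $\lambda_1K=AS_n$ for a linear map $A$ with $|\det A|=1$. The lattice $A^{-1}\Z^n$ has determinant $1$ and meets $\intr S_n$ only in $0$. By (CL) it equals $\Z^n$, so $A\in\GL_n(\Z)$.
\end{proof}

\section{Stability}\label{sec:stab}

For $n=1$ every centered body is a dilate of $S_1$, so assume $n\ge2$. For a centered body $K$ define the \emph{deficit}
\[
\eps(K)=1-\Pi\vol(K)/V_n\ \ge0 .
\]
It is invariant under dilations and under $\GL_n(\Z)$, and it is continuous in the Hausdorff metric. Implied constants in this section depend only on $n$.

\begin{lem}\label{lem:compact}
Let $K_\nu$ be centered bodies with $\eps(K_\nu)\to0$. Along a subsequence, $c_\nu U_\nu K_\nu\to S_n$ for suitable $c_\nu>0$ and $U_\nu\in\GL_n(\Z)$.
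\end{lem}

\begin{proof}
First suppose that the ratios $\lambda_n(K_\nu)/\lambda_1(K_\nu)$ are bounded. Scale so that $\lambda_1(K_\nu)=1$. A centered body satisfies $-K\subset nK$. So John's theorem, applied to $K_\nu\cap(-K_\nu)$, gives linear maps $A_\nu$ with $B\subset A_\nu K_\nu\subset n^{3/2}B$, where $B$ is the unit ball.

The lattices $A_\nu\Z^n$ have no nonzero point in $\intr B$, and they contain $n$ independent vectors of bounded length. Apply the selection theorems of Mahler and Blaschke. Along a subsequence, $A_\nu K_\nu$ converges, and $A_\nu\Z^n=E_\nu\Z^n$ for matrices $E_\nu$ with an invertible limit. Then $U_\nu=E_\nu^{-1}A_\nu\in\GL_n(\Z)$, and $U_\nu K_\nu$ converges to a centered body with $\lambda_1=1$ and deficit $0$. By Theorem \ref{thm:main} the limit is a unimodular image of $S_n$. This proves the lemma in this case. It also shows that $\lambda_n/\lambda_1\to1$ along the subsequence.

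It remains to exclude unbounded ratios. If they are unbounded, we may pass to a subsequence in which every $K=K_\nu$ has an index $i$ with $\lambda_{i+1}\ge2\lambda_i$. In adapted coordinates for $K$, put
\[
N_n=1,\qquad N_i=N_{i+1}\max\Bigl(1,\Bigl\lfloor\frac{\lambda_{i+1}}{2\lambda_i}\Bigr\rfloor\Bigr),\qquad\mu_i=N_i\lambda_i .
\]
All ratios $\mu_{i+1}/\mu_i$ lie in $[1,4]$, and at least one of them is at least $2$.

Let $\lambda_i'$ be the successive minima of $K$ for the lattice $\Lambda'=\bigoplus_iN_i\Z e_i$. Since $N_i$ divides $N_j$ for $j<i$, every vector of $\Lambda'$ in $\R^i\setminus\R^{i-1}$ lies in $N_i\Z^n$. So \eqref{eq:adapted} gives $\lambda_i'\ge\mu_i$. Let $K'$ be the image of $K$ under a linear map that takes $\Lambda'$ to $\Z^n$. Then
\[
1\ge1-\eps(K')=(1-\eps(K))\prod_i\frac{\lambda_i'}{\mu_i}.
\]
Hence $\eps(K'_\nu)\to0$ and $\lambda'_i/\mu_i\to1$ for every $i$. The ratios $\lambda'_n/\lambda'_1$ are therefore bounded and at least $2-o(1)$. This contradicts the first case, applied to $K_\nu'$.
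\end{proof}

\begin{lem}\label{lem:local}
Every centered body $K$ sufficiently close to $S_n$ satisfies
\[
\lambda_nK\subset\bigl(1+O(\eps(K))\bigr)S_n .
\]
\end{lem}

\begin{proof}
Put $x_0=-(x_1+\dots+x_n)$, so that $S_n=\{x:x_j\ge-1\text{ for }0\le j\le n\}$. For distinct $i,j\in\{0,\dots,n\}$, let $u_{ij}\in\Z^n$ be the point with $x_i=1$, $x_j=-1$ and all other coordinates $0$. It lies in the relative interior of the facet $\{x_j=-1\}$. Fixing either one of the two indices gives a basis of $\Z^n$.

Put $\gamma_{ij}=\|u_{ij}\|_K$. The assertion is invariant under dilations, so we may rescale $K$ by a factor close to $1$ and assume $\gamma_{01}=1$. Choose supporting linear forms $L_{ij}$ with
\[
L_{ij}\ge-1\text{ on }K,\qquad L_{ij}(u_{ij})=-\gamma_{ij}.
\]
Put
\[
\delta=\max_{i\ne j}\|L_{ij}-x_j\|,\qquad\eps=\eps(K),\qquad\kappa=\eps+\delta^2 .
\]
The simplex $S_n$ has only one supporting hyperplane at $u_{ij}$. Hence $\delta\to0$ and $\kappa\to0$ as $K\to S_n$. We will show that $\delta=O(\kappa)$.

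\smallskip\noindent\emph{Step 1: $K$ almost fills $n+1$ simplices.}
Fix $i$. The matrix $(-L_{ij}(u_{il}))_{j,l\ne i}$ has diagonal entries $\gamma_{ij}$ and off-diagonal entries $O(\delta)$. So its determinant is
\[
D_i=(1+O(\delta^2))\prod_{j\ne i}\gamma_{ij}.
\]
Let $\ell_i=\sum_{j\ne i}(1+L_{ij})$. The simplex
\[
\Sigma_i(s)=\{x:L_{ij}(x)\ge-1\text{ for all }j\ne i,\ \ \ell_i(x)\le s\}
\]
has volume $s^n/(n!\,D_i)$, and it meets $K$ exactly in $K\cap\{\ell_i\le s\}$.

Apply Lemma \ref{lem:slack} to $\ell_i$ and $D_i$. Here $\Delta(s)=\vol(\Sigma_i(s)\setminus K)$ is nonnegative and nondecreasing, and
\[
\Bigl(\frac T{n+1}\Bigr)^n=(1-\eps)(1+O(\delta^2))\,\frac{\prod_{j\ne i}\gamma_{ij}}{\Pi}.
\]
For any $n$ independent lattice vectors, the product of their norms $\|\cdot\|_K$ is at least $\Pi$. Hence $T\ge n+1-O(\kappa)$. The lemma then gives $T\le n+1$ and $(T-n)\Delta(n)=O(\kappa)$. That is,
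\begin{equation}\label{eq:loc}
\prod_{j\ne i}\gamma_{ij}\le(1+O(\kappa))\,\Pi,\qquad\vol(\Sigma_i(n)\setminus K)=O(\kappa).
\end{equation}

\smallskip\noindent\emph{Step 2: the $\gamma_{ij}$ almost agree.}
In the basis $(u_{il})_{l\ne i}$, replace $u_{ij}$ by $u_{ji}=-u_{ij}$, or by $u_{lj}=u_{ij}-u_{il}$ with $l\ne i,j$. The result is again a basis, so the product of its norms is at least $\Pi$. By \eqref{eq:loc},
\[
\gamma_{ij}\le(1+O(\kappa))\gamma_{ji},\qquad\gamma_{ij}\le(1+O(\kappa))\gamma_{lj}.
\]
The moves $(i,j)\to(j,i)$ and $(i,j)\to(l,j)$ are reversible and connect all ordered pairs. Since $\gamma_{01}=1$, we conclude that
\begin{equation}\label{eq:gamma}
\gamma_{ij}=1+O(\kappa)\qquad\text{for all }i\ne j.
\end{equation}

\smallskip\noindent\emph{Step 3: the forms belonging to one facet almost agree.}
Fix $j$. At the barycenter of the facet $\{x_j=-1\}$, all other coordinates equal $1/n$. Let $B_j$ be a fixed ball about this point on which $x_l\ge1/(2n)$ for all $l\ne j$. On $B_j$ we have $\ell_i=n-x_i+O(\delta)$. So for small $\delta$ and every $i\ne j$,
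\[
B_j\cap\Sigma_i(n)=B_j\cap\{L_{ij}\ge-1\}\supset B_j\cap K .
\]
By \eqref{eq:loc}, for $i,l\ne j$ the half-spaces $\{L_{ij}\ge-1\}$ and $\{L_{lj}\ge-1\}$ differ inside $B_j$ by a set of volume $O(\kappa)$.

Let $\omega$ be the $(n-1)$-dimensional disc in the facet that is concentric with $B_j$ and has half its radius. For $y\in\omega$, the ray from $0$ through $y$ meets the two bounding hyperplanes at $y/|L_{ij}(y)|$ and $y/|L_{lj}(y)|$. Both points lie in $B_j$ when $\delta$ is small. Integrating along these rays gives
\[
\int_\omega|L_{ij}-L_{lj}|=O(\kappa).
\]
Since $\omega$ spans $\R^n$ linearly, $L\mapsto\int_\omega|L|$ is a norm on linear forms. Hence $\|L_{ij}-L_{lj}\|=O(\kappa)$.

\smallskip\noindent\emph{Step 4: conclusion.}
By Step 3 and \eqref{eq:gamma}, for all $i,l\ne j$,
\[
L_{ij}(u_{lj})=-\gamma_{lj}+O(\kappa)=x_j(u_{lj})+O(\kappa).
\]
The vectors $(u_{lj})_{l\ne j}$ form a basis, so $\delta=O(\eps+\delta^2)$. As $\delta$ is small, $\delta=O(\eps)$. Therefore $x_j\ge-1-O(\eps)$ on $K$ for every $j$. Also $\lambda_n\le\max_j\gamma_{0j}=1+O(\eps)$, which proves the lemma.
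\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
By Lemma \ref{lem:compact} there is $\eps_n>0$ such that every centered $K$ with $\eps(K)\le\eps_n$ has an image $cUK$ to which Lemma \ref{lem:local} applies. This proves the inclusion. Taking volumes in it gives
\[
\frac{\lambda_n}{\lambda_1}\le\frac{\lambda_n^n\vol(K)}{\Pi\vol(K)}\le\frac{(1+O(\eps))^n}{1-\eps}=1+O(\eps).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stab}]
Here all $\lambda_i\ge1$, so Theorem \ref{thm:stab} applies. After a unimodular map,
\[
K\subset\lambda_nK\subset S':=(1+C\eps)S_n,\qquad\vol(S'\setminus K)=O(\eps).
\]
This gives the outer inclusion and the bound on the symmetric difference. Now suppose that $x\in(1-t)S'\setminus K$ with $0<t<1$. The set $x+t(S'\cap(-S'))$ lies in $S'$. A hyperplane separating $x$ from $K$ shows that at least half of this set lies outside $K$. So $t^n=O(\eps)$, which gives the inner inclusion.

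For optimality we use the following observation. If $U\in\GL_n(\Z)$ and $US_n\subset cS_n$ with $c<2$, then $US_n=S_n$. Indeed, the vertices of $US_n$ are lattice points with all $x_j>-2$, so they lie in $S_n$. Let $h>0$ be small.

The body $K=S_n\cap\{x_j\le n-h\text{ for }0\le j\le n\}$ is centered, by symmetry. It has volume $(1-\eps)V_n$ with $\eps=(n+1)^{1-n}h^n$. For every $U$ we have $\vol(K\triangle US_n)\ge\eps V_n$. If $(1-t)US_n\subset K$ with $t<1/2$, then $US_n=S_n$, and so $t\ge h/n$. This is a fixed multiple of $\eps^{1/n}$.

The body $K=\operatorname{diag}(1,1-h,\dots,1-h)S_n$ is centered and has no nonzero interior lattice point. It has volume $(1-\eps)V_n$ with $0<\eps\le(n-1)h$. Suppose that $K\subset(1+t)US_n$ with $t$ small. Since $S_n\subset(1+O(h))K$, the observation gives $US_n=S_n$. One vertex of $K$ has $x_0=-1-(n-1)h$, so $t\ge(n-1)h\ge\eps$.
\end{proof}

\end{document}
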